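\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{question}[subsection]{Question}

\def\R{{\mathbb R}}
\def\B{{\mathbb B}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Small manifolds without small minimal varieties]
{Small manifolds without small minimal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $2\le k<n$. We prove that every conformal class on every closed
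connected $n$-manifold contains metrics of unit diameter in which all
closed minimal $k$-dimensional submanifolds, singular ones included,
have arbitrarily large volume. In bounded geometry, the least such
volume can be exponential in the diameter, and this order of growth is
optimal.

With total volume in place of diameter, we give counterexamples whenever
$k\ge(\frac12+o(1))n$, using arithmetic quotients of the complex ball.
The question for the volume is left open when $k\le n/2$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Must a small Riemannian manifold contain a small minimal submanifold?
For closed geodesics this question goes back to M.~Gromov \cite{Gr}. In
higher dimensions it was taken up by A.~Nabutovsky and R.~Rotman
\cite{NR2}. Write $m_k(g)$ for the infimum of the masses of the nonzero
stationary integral $k$-varifolds in a closed manifold $(M^n,g)$. The
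upper bounds for $m_k$ in \cite{NR2} involve the homological filling
functions of $g$, along with its diameter or volume. This leaves the
problem of deciding whether there are bounds of the form
\begin{equation}
\label{eq:bounds}
m_k(g)\le C\diam(g)^k\qquad\text{or}\qquad m_k(g)\le C\vol(g)^{k/n}.
\end{equation}
We settle the first problem completely. For $k\ge2$ the bound fails on
every manifold, even if $C$ is allowed to depend on the conformal class.

\begin{theorem}
\label{thm:diam}
Let $(M,g_0)$ be a closed connected Riemannian manifold of dimension
$n\ge3$. There is a constant $c>0$ such that, for every sufficiently
large $D$, some metric $g$ conformal to $g_0$ satisfies
\[
|\sec(g)|\le1,\qquad \inj(g)\ge1,\qquad \diam(g)\le D,
\]
and $m_k(g)\ge e^{cD}$ for all $k$ with $2\le k<n$.
\end{theorem}

After rescaling, we obtain a sequence of metrics $g_j$ of unit diameter
in the given conformal class, with $m_k(g_j)\to\infty$ for all these $k$
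at once. The restriction $k\ge2$ is necessary, and no growth faster than
exponential is possible (see section~\ref{sec:upper}).

For the second bound in \eqref{eq:bounds} our answer is partial. It
covers, asymptotically, the upper half of the range of dimensions.

\begin{theorem}
\label{thm:vol}
Let $k<n$, and suppose that there is a prime $\ell$ with
\[
n-k+4\le\ell\le \tfrac n2+1 .
\]
Then there are closed Riemannian $n$-manifolds $(M_j,g_j)$ of nonpositive
curvature and unit volume, such that $\diam(g_j)\to0$ and
$m_k(g_j)\to\infty$.
\end{theorem}

By the prime number theorem, the hypothesis holds whenever
$(\frac12+\varepsilon)n\le k<n$ and $n\ge n(\varepsilon)$. It holds in
codimensions $2$ and $3$ as soon as $n\ge12$, and for all
$k\ge\frac n2+3$ when $\frac n2+1$ is prime.

The closest earlier result is due to M.~Fr\k{a}czyk and B.~Lowe
\cite{FL}. They prove that minimal varieties of low codimension in
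certain compact locally symmetric spaces have mass comparable to the
ambient volume. Their codimension is at most a constant times the rank,
hence $O(\sqrt n)$, or at most $2$ in the octonionic hyperbolic case.
The proof of Theorem~\ref{thm:vol} follows their idea of comparing the
growth of a minimal variety with the decay of spherical functions. We
reach codimension $\frac n2-3$ by applying it to a family of ball
quotients whose spectrum is almost tempered, by a theorem of N.~Bergeron
and L.~Clozel \cite{BC}.

Examples of this kind have increasingly complicated fundamental groups,
and say nothing about metrics on a given manifold. To prove
Theorem~\ref{thm:diam}, we triangulate $M$ and give each top-dimensional
simplex a version of its quasihyperbolic metric \cite{GP}, truncated at
distance $\delta$ from the boundary. The diameter is then of order
$\log(1/\delta)$. Convexity forces every minimal variety to approach the
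$(n-1)$-skeleton. The difficulty is to prevent it from remaining small
there, especially near faces of high codimension. We do this with two
vector fields:
\begin{enumerate}
\item[(a)] a dilation centered on the skeleton, which expands all
$k$-planes, but at a rate that decays away from the skeleton;
\item[(b)] a field pointing toward the skeleton, which expands $k$-planes
at a definite rate away from the skeleton, provided $k\ge2$.
\end{enumerate}
A combination of the two shows that the mass grows by a definite factor
at each of about $\log(1/\delta)$ consecutive scales.

Section~\ref{sec:upper} recalls the known upper bounds.
Section~\ref{sec:var} collects the facts we need about varifolds and
treats the sphere as an example. Theorem~\ref{thm:diam} is proved in
sections~\ref{sec:metric} and~\ref{sec:growth}, and
Theorem~\ref{thm:vol} in section~\ref{sec:ball}.
Section~\ref{sec:open} describes what remains open.

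\section{Upper bounds and their limits}
\label{sec:upper}

The min-max theory of F.~Almgren and J.~Pitts \cite{Pi} shows that
$m_k(g)$ is always finite. There are three situations in which it is
known to be controlled.

The first is dimension one. Both inequalities \eqref{eq:bounds} hold for
$k=1$, with constants depending only on $n$ \cite{NR1}. The second is the
setting of \cite{NR2}, where the homology of $M$ vanishes in degrees
$1,\dots,k-1$ and the filling functions are given; see also \cite{ZZ} for
manifolds with boundary. Theorem~\ref{thm:diam} shows that no topological
hypothesis allows one to drop the filling functions from the estimate by
the diameter. The third concerns hypersurfaces. Here the estimate by the
volume holds if the Ricci curvature is nonnegative \cite{GL}, \cite{Sa},
and also within a fixed conformal class \cite{GL}. Thus, in a conformal
class, the two inequalities \eqref{eq:bounds} behave differently.

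In the other direction, P.~Papasoglu and E.~Swenson \cite{PS} constructed
metrics on $S^3$ of small volume and diameter, in which every surface
cutting off a definite fraction of the volume is large. Such a result
bounds the width from below. It does not by itself bound $m_2$ from
below, since there may be minimal surfaces much smaller than the width.

\begin{remark}[Optimality of exponential growth]
Suppose that $|\sec(g)|\le1$, $\inj(g)\ge1$ and $\diam(g)\le D$. Then
$\vol(g)\le e^{CD}$ by volume comparison, and $M$ has a triangulation by
at most $C\vol(g)$ simplices, each uniformly bilipschitz to a standard
one. The fibers of a generic piecewise linear map $M\to\R^{n-k}$ have
volume at most $C\vol(g)$. Min-max theory produces a nonzero stationary
integral varifold whose mass is at most the supremum of these volumes
(see \cite[section~2]{FL}). Hence $m_k(g)\le e^{C'D}$, with $C'$
depending only on $n$.
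\end{remark}

\section{Minimal varieties and conformal changes}
\label{sec:var}

Let $Z$ be a vector field on $(M,g)$ and let $P$ be a tangent $k$-plane
with orthonormal basis $e_1,\dots,e_k$. Put
$\dv^g_PZ=\sum_i g(\nabla_{e_i}Z,e_i)$. If $\pi_P$ is the orthogonal
projection to $P$ and $\chi$ is a function, then
\begin{equation}
\label{eq:leibniz}
\dv^g_P(\chi Z)=\chi\dv^g_PZ+d\chi(\pi_PZ).
\end{equation}
A $k$-varifold $V$ is a Radon measure on the bundle of tangent
$k$-planes. We denote its projection to $M$ by $\mu$, and call $\mu(M)$
its mass.

\begin{definition}
A \emph{minimal $k$-variety} is a nonzero integral $k$-varifold $V$ such
that
\begin{equation}
\label{eq:stat}
\int\dv^g_PZ\;dV=0
\end{equation}
for every smooth compactly supported vector field $Z$.
\end{definition}

Closed immersed minimal submanifolds are examples, as are mass-minimizing
cycles. Integrality will be used only through the following standard
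consequence of the monotonicity formula \cite{Al}, \cite{Si}.

\begin{lemma}
\label{lem:local}
Let $V$ be a minimal $k$-variety in a complete $n$-manifold with
$|\sec|\le\Lambda$ and $\inj\ge1/\Lambda$. Then
$\mu(B(x,r))\ge c(n,\Lambda)\,r^k$ for all $x\in\spt\mu$ and $r\le1$.
\end{lemma}

Now let $g=\phi^{-2}g_0$. The projections $\pi_P$ are the same for the two
metrics. Since $2\dv_P^gZ$ is the trace on $P$ of the Lie derivative of
$g$ along $Z$, we have
\begin{equation}
\label{eq:conf}
\dv^g_PZ=\dv^{g_0}_PZ-k\,\frac{Z\phi}{\phi}.
\end{equation}

\begin{example}
\label{ex:sphere}
On the sphere there is a simple model for our construction. Glue two
hyperbolic $n$-balls of radius $L$ along their boundaries, and smooth the
metric within distance $1$ of the seam. We obtain a metric
$dt^2+a(t)^2g_{S^{n-1}}$ of bounded geometry, of diameter at most $2L$,
and of volume comparable to $e^{(n-1)L}$. The squared distance from the
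center of either ball is strictly convex away from the seam, so every
minimal variety comes within distance $1$ of the seam.

Regard a vector field $Z$ on $S^{n-1}$ as a field independent of $t$.
(For $k\ge2$ it can be cut off near the two centers in \eqref{eq:stat},
with an error tending to zero.) Then $\dv^g_PZ=\tr(T\nabla Z)$, where $T$
is the compression of $\pi_P$ to $TS^{n-1}$. Thus $0\le T\le1$ and
$\tr T\ge k-1$. Let $\nu$ be the projection of $\mu$ to $S^{n-1}$. The
usual proof of the monotonicity formula shows that
$e^{Cr^2}r^{1-k}\nu(B_r)$ is nondecreasing for $r\le1$. Starting from
$r=e^{-L}$ and using Lemma~\ref{lem:local}, we find
$m_k\ge c\,e^{(k-1)L}$.
\end{example}

In a general manifold the seam becomes the $(n-1)$-skeleton of a
triangulation. It is singular, and the argument above no longer applies.

\section{Construction of the metrics}
\label{sec:metric}

In this section and the next, gradients, Hessians, norms and balls refer
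to $g_0$. The letters $c$ and $C$ denote positive constants which do not
depend on the small parameter $\delta$.

Fix a smooth triangulation of $M$, so that each closed simplex is
smoothly embedded. Let $S$ be its $(n-1)$-skeleton. The barycentric
coordinates are Lipschitz functions on $M$. Define $f=0$ on $S$, and
\[
f=\Big(\frac1{\lambda_0}+\dots+\frac1{\lambda_n}\Big)^{-1}
\]
in the interior of an $n$-simplex with barycentric coordinates
$\lambda_0,\dots,\lambda_n$. Then
\begin{equation}
\label{eq:min}
\frac{\min_i\lambda_i}{n+1}\le f\le\min_i\lambda_i .
\end{equation}

\begin{lemma}
\label{lem:f}
The function $f$ is Lipschitz on $M$, and on $M\setminus S$ it is smooth
and has the following properties.
\begin{enumerate}
\item[(a)] $\Hess f\le Cg_0$, and $|\nabla^jf|\le C_jf^{1-j}$ for $j\ge1$.
\item[(b)] Its only critical points are the barycenters, and there
$\Hess f$ is negative definite. Outside any neighborhood of the
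barycenters, $|\nabla f|$ is bounded below by a positive constant.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\partial f/\partial\lambda_i=f^2/\lambda_i^2\le1$, so $f$ is
Lipschitz. By induction, a partial derivative of order $j$ is a linear
combination of terms $f^{a+1}\prod\lambda_i^{-b_i}$ with
$\sum b_i=a+j$. Each of these is at most $f^{1-j}$ by \eqref{eq:min}.

The harmonic mean is concave, so $f$ is concave in barycentric
coordinates. Its Riemannian Hessian differs from its coordinate Hessian
by a bounded term, because $df$ is bounded. This proves (a).

A critical point on the simplex has all $\lambda_i$ equal. It is a
nondegenerate maximum, since $\sum1/\lambda_i$ has positive definite
Hessian. Finally, concavity shows that the derivative of $f$ at $x$,
along the coordinate vector from $x$ to the barycenter, is at least
$\max f-f(x)$. This proves (b).
\end{proof}

For $q\in M$, let $e(q)$ be the smallest \emph{nonzero} barycentric
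coordinate of $q$. Let $r$ be the distance from $q$, and let
$X_q=r\nabla r$ be the dilation field, which is smooth near $q$. The next
estimate is uniform in $q$, whatever the dimension of the face containing
it.

\begin{lemma}
\label{lem:euler}
Let $q\in S$. At every point $x\notin S$ with $r(x)\le c\,e(q)$ we have
\[
X_qf\le f+Cr^2 .
\]
\end{lemma}

\begin{proof}
If $c$ is small, every barycentric coordinate which is positive at $q$ is
positive at $x$. Hence the closed $n$-simplex containing $x$ also contains
$q$. Use the barycentric coordinates $\lambda$ of this simplex, and put
$v=\lambda(x)-\lambda(q)$, so that $|v|\le Cr$. By Taylor's formula,
$X_q(x)=-\exp_x^{-1}(q)$ has coordinates $v+O(r^2)$. Concavity gives
\[
0=f(q)\le f(x)-df_x(v).
\]
Since $df$ is bounded, the lemma follows.
\end{proof}

We now make three choices, none of which depends on $\delta$.

First, fix a smooth function $h$ on $[0,\infty)$ with $0\le h'\le1$, such
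that $h=3$ on $[0,1]$ and $h(s)=s+1$ for $s\ge3$. Then
$s+1\le h(s)\le s+3$ for all $s$.

Second, let $C_0$ be an upper bound for the trace of $\Hess f$ on all
tangent planes of all dimensions. By Lemma~\ref{lem:f}, we can fix
$\varepsilon>0$ so small that
\begin{equation}
\label{eq:eps}
|\nabla f|^2>C_0\,\varepsilon\quad\text{on }\{0<f\le\varepsilon\}.
\end{equation}
We may assume that $C_0>0$.

Third, fix a neighborhood $U$ of the barycenters on which $\Hess f$ is
negative definite, and a number $W>0$ with $W|\nabla f|^2>C_0$ on
$M\setminus(S\cup U)$. Let $w$ be a smooth nondecreasing function which
vanishes on $[0,\varepsilon/2]$ and satisfies $w'=W$ on
$[\varepsilon,\infty)$.

\begin{definition}
For $0<\delta<\varepsilon/6$, put
\[
\phi=\delta\,h(f/\delta)\,e^{w(f)},\qquad g_\delta=\phi^{-2}g_0 .
\]
\end{definition}

The function $\phi$ equals $3\delta$ on $\{f\le\delta\}$, which is a
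neighborhood of $S$. Hence $g_\delta$ is a smooth metric.

\begin{lemma}
\label{lem:geom}
We have $|\sec(g_\delta)|\le C$, $\inj(g_\delta)\ge c$, and
$\diam(g_\delta)\le C\log(1/\delta)$.
\end{lemma}

\begin{proof}
The function $\phi$ is comparable to $f+\delta$. By Lemma~\ref{lem:f}(a)
and the chain rule, $|\nabla^j\phi|\le C_j\phi^{1-j}$. Take normal
coordinates for $g_0$ on $B(x,c\phi(x))$, and rescale them by
$1/\phi(x)$. In these coordinates $g_\delta$ is uniformly equivalent to
the Euclidean metric on a ball of fixed radius, and its derivatives are
uniformly bounded. This gives the first two assertions.

Join a point of a closed $n$-simplex to the barycenter by a coordinate
segment, parametrized by $t\in[0,1]$. By concavity $f\ge t\max f$ along
it, so its $g_\delta$-length is at most
$C\int_0^1dt/(t+\delta)\le C\log(1/\delta)$. As $M$ is connected and the
number of simplices is fixed, the bound on the diameter follows.
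\end{proof}

\section{Growth near the skeleton}
\label{sec:growth}

Fix $k$ with $2\le k<n$, and write $\dv_P$ for $\dv_P^{g_\delta}$.

\begin{lemma}
\label{lem:reach}
The support of every minimal $k$-variety in $(M,g_\delta)$ meets the set
$\{f\le3\delta\}$.
\end{lemma}

\begin{proof}
On $\{f>3\delta\}$ we have $\phi=(f+\delta)e^{w(f)}$, and
\eqref{eq:conf} gives
\[
\dv_P(-\nabla f)=-\tr_P\Hess f+k\,|\nabla f|^2
\Big(\frac1{f+\delta}+w'(f)\Big).
\]
This is positive for every $P$. Where $f\le\varepsilon$, use
\eqref{eq:eps} and $k/(f+\delta)\ge1/\varepsilon$. On $U$, the first term
is positive and the second is nonnegative. At the remaining points, use
the choice of $W$. By \eqref{eq:stat}, no minimal variety can be supported
in $\{f>3\delta\}$.
\end{proof}

\begin{lemma}
\label{lem:field}
There are constants $K,c_1>0$ with the following property, for all
sufficiently small $\delta$. Let $q\in S$ and
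\[
Z=KX_q-\phi\nabla\phi .
\]
On the ball about $q$ of radius $c_1\min(e(q),\sqrt\delta)$ we have
\[
\dv_PZ\ge c\quad\text{for every $k$-plane $P$},\qquad
|Z|\le C(r+\delta).
\]
\end{lemma}

\begin{proof}
On this ball $f\le Cr\le C\sqrt\delta$. For small $\delta$ it follows that
$w(f)=0$ and $\phi=\delta h(f/\delta)\le C(r+\delta)\le1$. Since
$|\nabla\phi|\le C$, the bound on $|Z|$ is clear.

We first consider $X_q$. We claim that
\[
X_q\phi\le\phi-\delta+Cr^2 .
\]
Where $f<\delta$ this holds because $\phi=3\delta$. Elsewhere,
Lemma~\ref{lem:euler} and $0\le h'\le1$ give
$X_q\phi=h'(f/\delta)X_qf\le f+Cr^2$, and $f\le\phi-\delta$. Moreover
$\dv^{g_0}_PX_q\ge k-Cr^2$. So \eqref{eq:conf} yields
\begin{equation}
\label{eq:X}
\dv_PX_q\ge k\,\frac{\delta-Cr^2}{\phi}-Cr^2\ge\frac\delta\phi,
\end{equation}
provided that $c_1$ is small enough.

Next let $Y=-\phi\nabla\phi$. By \eqref{eq:conf},
\begin{align*}
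\dv_PY&=k|\nabla\phi|^2-|\pi_P\nabla\phi|^2-\phi\,\tr_P\Hess\phi\\
&\ge(k-1)|\nabla\phi|^2-\phi\,\tr_P\Hess\phi ,
\end{align*}
and $\Hess\phi=h'\Hess f+\delta^{-1}h''\,df\otimes df$. Where
$f\ge3\delta$, we have $h'=1$ and $h''=0$. Since $k\ge2$, we obtain from
\eqref{eq:eps}
\[
\dv_PY\ge|\nabla f|^2-C_0\phi\ge C_0\varepsilon/2
\]
for small $\delta$. Where $f\le3\delta$, we have $\phi\le4\delta$, so that
$\dv_PY\ge-C$ and $\delta/\phi\ge1/4$. In both cases,
\begin{equation}
\label{eq:Y}
\dv_PY\ge \frac{C_0\varepsilon}2-K\,\frac\delta\phi
\end{equation}
for a suitable constant $K$. Now add $K$ times \eqref{eq:X} to
\eqref{eq:Y}.
\end{proof}

\begin{remark}
The factor $k-1$ in the estimate for $Y$ is where the hypothesis $k\ge2$
is essential. A geodesic can run straight from one barycenter to another.
A surface following it must widen exponentially as it approaches $S$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:diam}]
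Let $V$ be a minimal $k$-variety in $(M,g_\delta)$, with $\delta$ small.
Let $q\in S$, write $B_\rho=B(q,\rho)$, and suppose that
\begin{equation}
\label{eq:range}
\delta\le\rho\le\tfrac12c_1\min(e(q),\sqrt\delta).
\end{equation}
Take a cutoff function $0\le\chi\le1$ supported in $B_{2\rho}$, equal to
$1$ on $B_\rho$, with $|\nabla\chi|\le2/\rho$. By \eqref{eq:leibniz},
\eqref{eq:stat} and Lemma~\ref{lem:field},
\[
c\,\mu(B_\rho)\le\int\chi\dv_PZ\,dV=-\int d\chi(\pi_PZ)\,dV
\le C\,\mu(B_{2\rho}\setminus B_\rho).
\]
As in the hole-filling argument of K.-O.~Widman \cite{Wi}, we rewrite this
as
\begin{equation}
\label{eq:double}
\mu(B_{2\rho})\ge2^{\beta}\mu(B_\rho),
\end{equation}
with $\beta>0$ independent of $\delta$, $q$, $\rho$ and $V$.

It remains to find a center $q$ for which \eqref{eq:double} can be
iterated many times. By Lemma~\ref{lem:reach}, there is a point
$p\in\spt\mu$ with $f(p)\le3\delta$. On $B(p,\delta)$ the function $\phi$
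is comparable to $\delta$, so this ball contains a $g_\delta$-ball about
$p$ of radius $c$. Lemmas~\ref{lem:local} and~\ref{lem:geom} give
\begin{equation}
\label{eq:seed}
\mu(B(p,\delta))\ge c .
\end{equation}

Put $\alpha=1/(2n+6)$ and $s_j=\delta^{1-j\alpha}$ for $1\le j\le n+2$.
Thus $s_{n+2}=\delta^{1/2+\alpha}<\sqrt\delta$. Consider the $n+1$
barycentric coordinates of $p$ in a closed $n$-simplex containing it. By
\eqref{eq:min}, one of them is at most $3(n+1)\delta\le s_1$. Therefore
one of the $n+1$ intervals $(s_j,s_{j+1}]$ contains none of them. Fix such
a $j$.

Define $q$ by replacing with zero all coordinates of $p$ which are at most
$s_j$, and adding their sum to the largest coordinate. Then $q\in S$ and
$e(q)>s_{j+1}$, while the distance from $p$ to $q$ is at most $Cs_j$. In
particular $B(p,\delta)\subset B(q,C_1s_j)$ for some constant $C_1\ge1$.
Condition \eqref{eq:range} holds for
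$C_1s_j\le\rho\le\frac12c_1s_{j+1}$. Iterating \eqref{eq:double} over this
range, and starting from \eqref{eq:seed}, we obtain
\[
\mu(M)\ge c\,(s_{j+1}/s_j)^\beta=c\,\delta^{-\alpha\beta}.
\]

The metric $g_\delta$ does not depend on $k$, so we may take the same
constants for all $k$. By Lemma~\ref{lem:geom}, a fixed multiple $g$ of
$g_\delta$ has $|\sec|\le1$, $\inj\ge1$ and diameter at most
$C_2\log(1/\delta)$. Taking $\delta=e^{-D/C_2}$ proves the theorem.
\end{proof}

\section{Ball quotients and the total volume}
\label{sec:ball}

Let $\ell=d+1$ be an odd prime. Let $\B$ be complex hyperbolic space of
complex dimension $d$, with sectional curvatures in $[-4,-1]$. Spheres of
radius $r$ in $\B$ have area at most $Ce^{2dr}$. In this section all
constants depend only on the dimensions.

Let $E$ be a totally imaginary quadratic extension of a totally real
number field. Take a central division algebra of degree $\ell$ over $E$,
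with an involution of the second kind whose special unitary group is
$SU(d,1)$ at one real place and compact at the others. Such groups exist
for every $\ell$. They are anisotropic, so their torsion-free congruence
subgroups $\Gamma$ define closed manifolds $N=\Gamma\backslash\B$. We use
the following consequence of \cite[Th\'eor\`eme 10.3.1]{BC}, applied to
spherical representations.

\begin{theorem}[Bergeron--Clozel]
\label{thm:BC}
Every nonzero eigenvalue of the Laplacian on functions on $N$ is at least
$d^2-1$.
\end{theorem}

To explain the normalization, write an eigenvalue as $d^2-s^2$, so that
the constants correspond to $s=d$. Since $\ell$ is prime, the base change
to $GL_\ell$ of an infinite-dimensional automorphic representation is
cuspidal. Its archimedean exponents $\pm\operatorname{Re}s/2$ are therefore
at most $1/2$ in absolute value. Thus $|\operatorname{Re}s|\le1$, which is
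the assertion of the theorem.

\begin{prop}
\label{prop:linear}
Let $T=\R^m/\mathbb Z^m$ with $m\ge0$, let $M=N\times T$, and let
$n=2d+m$. If $1\le n-k\le d-3$, then every minimal $k$-variety in $M$ has
mass at least $c\,\vol(N)$.
\end{prop}

\begin{proof}
Let $\tilde\mu$ be the lift of $\mu$ to $\B\times T$. For $x\in\B$ and
$R>0$, put
\[
F_R(x)=\tilde\mu\big(B(x,R)\times T\big).
\]
These functions are bounded and $\Gamma$-invariant, and we regard them as
elements of $L^2(N)$. We estimate their growth in $R$ in two ways.

The lower bound is a monotonicity formula of the kind used in \cite{An}
and \cite{FL}. Let $r$ be the distance from $x$ in $\B$, and regard
$u=\log\cosh r$ as a smooth proper function on $\B\times T$. Then
$|\nabla u|\le1$ and $r-1\le u\le r$. On $\B$, the Hessian of $u$ has
eigenvalues $\cosh^{-2}r$, then $1$ with multiplicity $2d-2$, and
$1+\tanh^2r$. On $\B\times T$ it is therefore nonnegative, with at most
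$m+1$ eigenvalues smaller than $1$. For every $k$-plane $P$,
\[
\tr_P\Hess u\ge k-m-1=2d-(n-k)-1\ge d+2 .
\]
Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,0]$ and
$\chi=0$ on $[1,\infty)$. Put $G(t)=\int\chi(u-t)\,d\tilde\mu$. Applying
\eqref{eq:stat} to $\chi(u-t)\nabla u$ gives $G'\ge(d+2)G$. Since
$F_1(x)\le G(1)$ and $G(t)\le F_{t+2}(x)$, we obtain
\begin{equation}
\label{eq:lower}
F_R\ge e^{(d+2)(R-3)}F_1\qquad(R\ge3).
\end{equation}

For the upper bound, let $b_R$ be the volume of an $R$-ball in $\B$, and
let $A_R$ be the operator on $L^2(N)$ given by integration over $R$-balls
in $\B$. Fubini's theorem gives
\begin{equation}
\label{eq:fubini}
b_1F_R\le A_{R+1}F_1,\qquad \int_NF_1=b_1\,\mu(M).
\end{equation}
The operator $A_R$ multiplies constants by $b_R$. It multiplies an
eigenfunction with eigenvalue $d^2-s^2$ by the integral over an $R$-ball
of the spherical function $\varphi_s$. The standard estimates
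\cite[section~4.6]{GV} read
\[
|\varphi_s(r)|\le e^{|\operatorname{Re}s|r}\varphi_0(r)
\le C(1+r)\,e^{(|\operatorname{Re}s|-d)r}.
\]
By Theorem~\ref{thm:BC}, for $R\ge1$ the norm of $A_R$ on functions of
mean zero is at most $CRe^{(d+1)R}$. Combining this with \eqref{eq:lower}
and \eqref{eq:fubini}, we find
\[
e^{(d+2)(R-3)}\|F_1\|_2\le
\frac{b_{R+1}\,\mu(M)}{\sqrt{\vol(N)}}+CRe^{(d+1)R}\|F_1\|_2 .
\]
Fix $R$, depending only on $d$, so large that the last term is at most
half of the left side. Then
\begin{equation}
\label{eq:l2}
\|F_1\|_2^2\le C\,\frac{\mu(M)^2}{\vol(N)} .
\end{equation}

Finally, let $(y,z)\in\spt\tilde\mu$. Lemma~\ref{lem:local}, applied in
$\B\times T$, shows that $F_1\ge c$ on $B(y,\frac12)$. Another application
of Fubini's theorem gives
\[
\|F_1\|_2^2\ge\int_NF_1F_{1/2}
=\int_M\Big(\int_{B(y,1/2)}F_1\Big)\,d\mu(y,z)\ge c\,\mu(M).
\]
Together with \eqref{eq:l2}, this proves the proposition.
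\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vol}]
The prime $\ell$ is at least $5$. With $d=\ell-1$, the hypothesis says
that $n-k\le d-3$ and $m=n-2d\ge0$. Choose congruence covers $N_j$ of a
fixed manifold $N$ as above, with volumes $v_j\to\infty$.

The volumes of unit balls in $N_j$ are bounded below. So are the Cheeger
constants, by Theorem~\ref{thm:BC} and Buser's inequality \cite{Bu}. Hence
balls grow exponentially until they fill half of $N_j$, and
$\diam(N_j)=O(\log v_j)$. Rescale $M_j=N_j\times T$ to have unit volume.
Its diameter becomes $O(v_j^{-1/n}\log v_j)$, while
Proposition~\ref{prop:linear} gives $m_k\ge c\,v_j^{1-k/n}$.
\end{proof}

\section{The lower half of the dimensions}
\label{sec:open}

The proof of Proposition~\ref{prop:linear} requires a minimal variety to
grow faster than the square root of the volume of balls. Even a tempered
spectrum would not take this argument below $k=n/2$. Furthermore, unlike
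Theorem~\ref{thm:diam}, it gives no control over the topology of the
examples. We have not been able to answer the following question.

\begin{question}
Let $2\le k\le n/2$. Are there closed Riemannian $n$-manifolds of unit
volume with $m_k$ arbitrarily large? For $2\le k\le n-2$, are there such
metrics on the sphere $S^n$?
\end{question}

Example~\ref{ex:sphere} gives some information for every $k\ge2$. In that
example the diameter is logarithmic in the volume, and
$m_k\ge c\,\vol^{(k-1)/(n-1)}$. Thus an inequality
$m_k\le C\diam^a\vol^b$ can hold for all metrics on $S^n$ only if
$b\ge\frac{k-1}{n-1}$. This falls short of the exponent $\frac kn$ in
\eqref{eq:bounds} by less than $\frac1n$.

\begin{thebibliography}{NR2}

\bibitem[Al]{Al} W.~K.~Allard, \emph{On the first variation of a
varifold}, Ann. of Math. \textbf{95} (1972), 417--491.

\bibitem[An]{An} M.~Anderson, \emph{Complete minimal varieties in
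hyperbolic space}, Invent. Math. \textbf{69} (1982), 477--494.

\bibitem[BC]{BC} N.~Bergeron and L.~Clozel, \emph{Spectre automorphe des
vari\'et\'es hyperboliques et applications topologiques}, Ast\'erisque
\textbf{303} (2005); arXiv:math/0411385.

\bibitem[Bu]{Bu} P.~Buser, \emph{A note on the isoperimetric constant},
Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 213--230.

\bibitem[FL]{FL} M.~Fr\k{a}czyk and B.~Lowe, \emph{Minimal submanifolds
and waists of locally symmetric spaces}, arXiv:2609.40200.

\bibitem[GV]{GV} R.~Gangolli and V.~S.~Varadarajan, \emph{Harmonic
analysis of spherical functions on real reductive groups}, Springer, 1988.

\bibitem[GP]{GP} F.~Gehring and B.~Palka, \emph{Quasiconformally
homogeneous domains}, J. Analyse Math. \textbf{30} (1976), 172--199.

\bibitem[GL]{GL} P.~Glynn-Adey and Y.~Liokumovich, \emph{Width, Ricci
curvature, and minimal hypersurfaces}, J. Differential Geom. \textbf{105}
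(2017), 33--54.

\bibitem[Gr]{Gr} M.~Gromov, \emph{Filling Riemannian manifolds},
J. Differential Geom. \textbf{18} (1983), 1--147.

\bibitem[NR1]{NR1} A.~Nabutovsky and R.~Rotman, \emph{Volume, diameter and
the minimal mass of a stationary $1$-cycle}, Geom. Funct. Anal.
\textbf{14} (2004), 748--790.

\bibitem[NR2]{NR2} A.~Nabutovsky and R.~Rotman, \emph{Curvature-free upper
bounds for the smallest area of a minimal surface}, Geom. Funct. Anal.
\textbf{16} (2006), 453--475.

\bibitem[PS]{PS} P.~Papasoglu and E.~Swenson, \emph{A sphere hard to cut},
Proc. Amer. Math. Soc. \textbf{144} (2016).

\bibitem[Pi]{Pi} J.~Pitts, \emph{Existence and regularity of minimal
surfaces on Riemannian manifolds}, Princeton University Press, 1981.

\bibitem[Sa]{Sa} S.~Sabourau, \emph{Volume of minimal hypersurfaces in
manifolds with nonnegative Ricci curvature}, J. Reine Angew. Math.
\textbf{731} (2017), 1--19.

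\bibitem[Si]{Si} L.~Simon, \emph{Lectures on geometric measure theory},
Australian National University, 1983.

\bibitem[Wi]{Wi} K.-O.~Widman, \emph{H\"older continuity of solutions of
elliptic systems}, Manuscripta Math. \textbf{5} (1971), 299--308.

\bibitem[ZZ]{ZZ} T.~Zhang and Z.~Zhu, \emph{Free-boundary minimal
varifolds II: relative filling bounds}, arXiv:2611.36864.

\end{thebibliography}

\end{document}
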